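# Smooth structures that carry Anosov diffeomorphisms and expanding maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth structures on an infranilmanifold of dimension at least five carry an expanding map, or an Anosov diffeomorphism, in a given homotopy class. In the Anosov case we assume that neither invariant bundle has rank four. It follows that every exotic torus of dimension at least six carries an Anosov diffeomorphism. It also follows that, outside dimension four, the existence of an expanding map does not depend on the smooth structure. The existence of an Anosov diffeomorphism does depend on it.

## 1. Introduction

Manifolds carrying dynamics are closed and connected. The maps we construct are $C^\infty$, and the non-existence results hold for $C^1$ maps. We write $s,u$ for the ranks of the stable and unstable bundles $E^s,E^u$. The *codimension* of an Anosov diffeomorphism is $\min(s,u)$.

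Every manifold with an expanding map is homeomorphic to an infranilmanifold [Sh, G]. So is every manifold known to have an Anosov diffeomorphism. We ask which smooth structures occur.

**Previous results.**

* Farrell and Jones constructed codimension one Anosov diffeomorphisms [FJ1] and expanding maps [FJ2] on manifolds $T^n\#\Sigma$, with $\Sigma$ an exotic sphere.
* Farrell and Gogolev [FG1] constructed codimension $k$ Anosov diffeomorphisms on $M\#\Sigma$ for $\Sigma$ in the Gromoll group $\Gamma^n_{k+1}$. They assumed that $M$ has a codimension $k$ Anosov automorphism commuting with an expanding endomorphism. They asked about smooth structures that do not come from exotic spheres, in particular PL-exotic tori.
* In [FG2] they found, in each dimension $n\ge7$, a PL-exotic torus with an expanding map.
* Anosov actions of $\mathbb Z^r$ without rank one factors force the standard structure [FKS, RW]. I know of no earlier example in which the smooth structure rules out every Anosov diffeomorphism.

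**New results.** A homeomorphism $g:N\to M$ of closed smooth manifolds has a class $[g]$ in the finite abelian group $[M,\mathrm{Top}/O]$. For a rank $k$ vector bundle $\xi$ over $M$, let $\mathcal S(\xi)$ be the set of homotopy classes of sections of the associated bundle with fibre $\mathrm{Top}(k)/O(k)$. Stabilisation gives a map $\mathrm{st}:\mathcal S(\xi)\to[M,\mathrm{Top}/O]$.

**Theorem A.** *Let $M$ be an infranilmanifold of dimension $n\ge5$, and let $g:N\to M$ be a homeomorphism from a smooth manifold.*

1. *Let $f$ be an expanding map of $M$. Then $g^{-1}fg$ is homotopic to an expanding map of $N$ if and only if $f^*[g]=[g]$.*
2. *Let $f$ be an Anosov diffeomorphism of $M$ with $s,u\ne4$. Then $g^{-1}fg$ is homotopic to an Anosov diffeomorphism of $N$ if and only if*
$$[g]=\mathrm{st}\,\sigma^s+\mathrm{st}\,\sigma^u$$
*for some $f$-invariant classes $\sigma^s\in\mathcal S(E^s)$ and $\sigma^u\in\mathcal S(E^u)$. The condition is necessary for all $s,u$.*

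**Theorem B.** *In every dimension other than four, a smooth manifold homeomorphic to a manifold with an expanding map itself has an expanding map.*

**Theorem C.** *For $n\ge6$, every smooth manifold homeomorphic to $T^n$ has an Anosov diffeomorphism.*

**Theorem D.** *Let $n=6$, or let $n\ge39$ with $n\equiv3\pmod4$. There is an $n$-dimensional nilmanifold with an Anosov automorphism that is homeomorphic to a smooth manifold with no Anosov diffeomorphism.*

Leaves of dimension four are not covered by the construction. In particular, the exotic $5$-tori singled out in [FG1] are not completely settled. We show that they have expanding maps and have no Anosov diffeomorphisms of codimension two. Codimension one remains open for them.

**Method.** We pull back one fixed exotic foliated model by a rapidly oscillating map. This concentrates the exotic structure in an $\varepsilon$-neighbourhood of a codimension two subset of the mapping torus. The distortion caused by crossing this neighbourhood is bounded independently of $\varepsilon$. By general position, orbits cross it so rarely that hyperbolicity survives.

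Absorbing bounded distortion by long return times is an idea from [FG1]. The general position argument is of the kind used in [L]. The induction in Lemma 2 is the usual one in Gromov's $h$-principle.

## 2. Background

Put $F_k=\mathrm{Top}(k)/O(k)$ and $F=\mathrm{Top}/O$.

A *formal smoothing* of a vector bundle $\xi$ over $X$ is a continuous family of germs of smooth structures at the origins of its fibres. It is represented by a vector bundle $\xi'$ and a microbundle isomorphism $\psi:\xi'\to\xi$. The identity represents the *standard* one. A *concordance* is a formal smoothing over $X\times[0,1]$. By the Kister–Mazur theorem, $\mathcal S(\xi)$ is the set of concordance classes.

A *bundle map* is a map that is a linear isomorphism on each fibre. Formal smoothings pull back under bundle maps. The map $\mathrm{st}$ is natural and takes Whitney sums to sums.

We often use *rescaling*. If $\psi$ is differentiable at the origin of each fibre, locally uniformly in $X$ and with invertible derivative, then $t^{-1}\psi(tv)$ is an isotopy from $\psi$ to its derivative.

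We use the following published results.

**(S1)** $F$ is an infinite loop space with finite homotopy groups. We have $\pi_3F=\mathbb Z/2$, $\pi_iF=0$ for the other $i\le6$, and $\pi_nF=\Theta_n$ for $n\ge5$. For $k\ge5$ the map $F_k\to F$ is $(k+2)$-connected [KS, Essay V, §5]. For $k\le3$ the space $F_k$ is contractible; the case $k=3$ uses [H].

**(S2)** A homeomorphism $g:N\to M$, written in exponential charts, is a formal smoothing of $TM$. Its stabilisation is $[g]$. In dimension at least five, every class in $[M,F]$ occurs. Two classes agree exactly when the smooth structures are concordant, and concordant structures are isotopic [KS, Essays I, IV]. Also $[g\circ g']=[g]+(g^{-1})^*[g']$.

Let $\mathcal F$ be a smooth foliation with leaves of dimension $u$. A *sliced smoothing* of an open set is a new smooth structure for which the local submersions defining $\mathcal F$ remain smooth submersions. It gives new smooth structures on the leaves. Their germs define a formal smoothing of $T\mathcal F$, called its *derivative*.

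**(S3)** Let $u\ge5$, and foliate $\mathbb R^l\times\mathbb R^u$ by the second factor. Let $I=I_1\times I_2$ be a product of cubes, of any dimensions, in the two factors. Suppose a formal smoothing $\sigma$ is defined near $I$, and near $\partial I$ is the derivative of a sliced smoothing. Then the germ of that sliced smoothing at $\partial I$ extends to a neighbourhood of $I$, with derivative concordant to $\sigma$ relative to a neighbourhood of $\partial I$.

This is the relative parametrised classification theorem [KS, Essay V, §1, using Essay II], written out for a cube of parameters. There the derivative is shown to be a weak equivalence from smoothings to formal smoothings, with restriction to germs a fibration on both sides.

Now let $M$ be an infranilmanifold of dimension at least five and $g:N\to M$ a homeomorphism.

**(R1)** The class $[g]$ depends only on the homotopy class of $g$. Indeed, topological rigidity of $M\times[0,1]$ relative to its boundary [FH] turns a homotopy into a concordance.

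**(R2)** An Anosov diffeomorphism or expanding map $f'$ of $N$ is conjugate to an affine one by a homeomorphism homotopic to $g$. If $gf'g^{-1}$ is homotopic to a given map $f$ of the same kind, such a homeomorphism can be chosen to conjugate $f'$ to $f$ [Fr, Ma, Sh]. This is a topological statement, valid for any smooth structure; see [Su], with the correction in [D].

## 3. The obstruction

**Proposition 1.** *Let $g:N\to M$ be a topological conjugacy between $C^1$ Anosov diffeomorphisms $f'$ and $f$ of closed manifolds. Then $[g]=\mathrm{st}\,\sigma^s+\mathrm{st}\,\sigma^u$ for $f$-invariant classes $\sigma^s\in\mathcal S(E^s)$ and $\sigma^u\in\mathcal S(E^u)$.*

*Proof.* In the exponential chart at $x$, the local stable and unstable manifolds are graphs over $E^s_x$ and $E^u_x$. Let $\gamma^s_x,\gamma^u_x$ be their graph parametrisations. They depend continuously on $x$ in the $C^1$ topology. For small $(v,w)\in E^s_x\oplus E^u_x$, put
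$$c_x(v,w)=W^u_{\rm loc}(\gamma^s_xv)\cap W^s_{\rm loc}(\gamma^u_xw).$$
By local product structure, this is a continuous family of topological charts.

The leaves are $C^1$ and are tangent to continuous bundles. Hence
$$\exp_x^{-1}c_x(v,w)=v+w+o(|v|+|w|)$$
uniformly in $x$. Rescaling therefore isotopes these charts to the exponential charts. The same holds on $N$, so we may use these charts to compute $[g]$.

A conjugacy preserves local stable and unstable manifolds. In these charts $g$ is thus exactly a Whitney sum $\psi^s\oplus\psi^u$, and we let $\sigma^s,\sigma^u$ be the classes of the summands.

The map $\psi^s$ intertwines the germs of $f'$ and $f$ along stable leaves. These germs are $C^1$, so rescaling isotopes them to their derivatives. Hence $f^*\sigma^s=\sigma^s$. The same argument applies to $\sigma^u$. ∎

## 4. Two lemmas in smoothing theory

**Lemma 2.** *Let $\mathcal F$ be a smooth foliation of a manifold $Z$ with leaves of dimension $u\ge5$. Let $\sigma$ be a formal smoothing of $T\mathcal F$ that is standard near a closed set $Z_0$, and let $Z_1$ be compact. Then a neighbourhood of $Z_0\cup Z_1$ has a sliced smoothing that is standard near $Z_0$ and whose class, as a smooth structure, is $\mathrm{st}\,\sigma$.*

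*Proof.* Cover $Z_1$ by finitely many compact sets, each in a foliation chart. Suppose inductively that, after a concordance, $\sigma$ is the derivative of a sliced smoothing near a closed set $A\supset Z_0$.

Cover the next compact set by a finite complex of small product cubes in its chart. Take the cubes so small that those meeting $A$ lie in the domain of the sliced smoothing, and add those cubes to $A$.

Treat the remaining faces $I$ in order of increasing dimension. Each meets the set already treated exactly in $\partial I$, so (S3) extends the smoothing over a neighbourhood of $I$. A cut-off function turns the concordance from (S3) into a global one that is constant near the set already treated. This gives a sliced smoothing $Z'$ whose derivative is concordant to $\sigma$.

To compute its class, use on both $Z'$ and $Z$ the smooth charts obtained by first moving transversally, with coordinate $h$, and then along a leaf, with coordinate $w$. In these charts the identity $Z'\to Z$ has the form
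$$(w,h)\mapsto(\psi(w,h),\beta(h)),$$
where $\beta$ is a continuous family of diffeomorphism germs. The isotopy $(\psi(w,th),\,t^{-1}\beta(th))$ ends at the Whitney sum of the leafwise derivative and a linear isomorphism. ∎

Let $D_a\subset\mathbb R^k$ be the closed ball of radius $a$.

**Lemma 3.** *Given a closed connected Riemannian $n$-manifold $M$, $n\ge5$, and an integer $k\ge1$, there is $\delta\in(0,1)$ with the following property.*

*Let $\Sigma$ be a smooth structure on $M\times\operatorname{int}D_3$, of class $\alpha\in[M,F]$. Let $M'$ be a nonempty closed smooth $n$-manifold, $p:M'\to M$ a continuous map, and $e:M'\times D_2\to(M\times\operatorname{int}D_3)_\Sigma$ a smooth embedding with*
$$\operatorname{dist}\big(e(z,v),(pz,v)\big)<\delta\quad\text{for all }z,v.$$
*Then $p$ is homotopic to a homeomorphism $g$ with $[g]=\alpha$.*

*Proof.* The image of $e$ meets $M\times D_1$ in a nonempty open and closed subset, so it contains $M\times D_1$. Put $\pi=\mathrm{pr}_{M'}\circ e^{-1}$ and $p'(x)=\pi(x,0)$.

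The map $p\pi$ is $\delta$-close to $\mathrm{pr}_M$. In particular $pp'$ is $\delta$-close to the identity. Applying $\pi$ to the short geodesic from $(pz,0)$ to $e(z,0)$ gives a homotopy from $p'p$ to the identity, whose tracks have $p$-images of diameter less than $4\delta$. Thus $p$ is a $4\delta$-equivalence, with control in the fixed manifold $M$.

By the $\alpha$-approximation theorem [CF], $p$ is close to a homeomorphism $g$, as close as we wish if $\delta$ is small. Then $e\circ(g^{-1}\times\mathrm{id})$ is an embedding close to the inclusion. By [EK, Theorem 5.1], its restriction to $M\times\operatorname{int}D_1$ is isotopic to the inclusion through embeddings.

The two embeddings therefore pull $\Sigma$ back to concordant structures. Their classes are $[g]$ and $\alpha$. ∎

## 5. The construction

For an expanding map we set $E^u=TM$ and $E^s=0$.

**Proposition 4.** *Let $f$ be a smooth Anosov diffeomorphism or expanding map of any closed $n$-manifold $M$, with $u\ge5$. Let $\sigma\in\mathcal S(E^u)$ be $f$-invariant. Then there are a smooth manifold $M'$, a map $f':M'\to M'$ of the same kind, and a homeomorphism $g:M'\to M$ with*
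$$gf'\simeq fg,\qquad [g]=\mathrm{st}\,\sigma .$$
*In the Anosov case there is also a bundle map $S:E^s(f')\to E^s(f)$, covering a map homotopic to $g$, such that $S\circ Df'$ and $Df\circ S$ are homotopic through bundle maps.*

Fix a smooth metric on $M$ and $\mu>1$ such that $Df$ expands $E^u$, and contracts $E^s$, by a factor of at least $\mu$. Let $\pi^s$ be the projection onto $E^s$ along $E^u$. Put $W=M\times[0,1]$.

### Step 1. A fixed model

Choose an embedding $\iota$ of $M$ in a Euclidean space, and define $\Phi:W\to\mathbb R^d$ by
$$\Phi(x,t)=\big(e^{2\pi it},\ t(1-t)\,\iota(x),\ (1-t)\,\iota(x)+t\,\iota(fx)\big).$$
Each $\Phi(\cdot,t)$ is an immersion. The image $X$ is a copy of the mapping torus $W/\big((x,1)\sim(fx,0)\big)$, and is a neighbourhood retract.

The planes $d\Phi(E^u)$ form a continuous subbundle $\xi\subset X\times\mathbb R^d$. A concordance from $\sigma$ to $f^*\sigma$ gives a formal smoothing of $\xi$ extending $\sigma$. Extend the bundle and its formal smoothing to an open neighbourhood $U$ of $X$ by a retraction.

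After multiplying $\Phi$ by a large constant, we may assume the following for every $x\in X$. The closed ball of radius $2\sqrt d$ about $x$ lies in $U$, and on it $\xi$ makes an angle at most $\pi/8$ with $\xi_x$. Let $U_1$ be the union of these balls.

Let $\Delta\subset\mathbb R^d$ be the graph consisting of the points with at most one coordinate outside $\frac12+\mathbb Z$. With $\mathbf 1=(1,\dots,1)$, put
$$\Lambda=\{(r,\tau)\in U\times\mathbb R/\mathbb Z:\ r+\tau\mathbf 1\in\Delta\}.$$
This is a closed $2$-dimensional subpolyhedron, and $F_u$ is $2$-connected by (S1). So we can pull the formal smoothing back to $U\times\mathbb R/\mathbb Z$ and make it standard near $\Lambda$ by a concordance.

Embed the Grassmannian $\mathrm{Gr}$ of $u$-planes in $\mathbb R^d$ in a Euclidean space, with an open tubular neighbourhood $\mathcal G$. For $y=(r,\tau,A)\in U\times\mathbb R/\mathbb Z\times\mathcal G$, let $P_y$ be the plane to which $A$ retracts. Define:

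* $Y$, the open set where $P_y$ projects isomorphically to $\xi_r$ under orthogonal projection;
* $Y_0\subset Y$, the closed set where $(r,\tau)\in\Lambda$;
* $Y_1\subset Y$, the compact set where $r\in U_1$, $A\in\mathrm{Gr}$ and $\angle(A,\xi_r)\le\pi/4$.

Let $Z=Y\times T^d$ and $k=\dim Z$. This is an open subset of a product of lines and circles. We give it the flat metric and identify its tangent spaces with $\mathbb R^k$. Let $\delta=\delta(M,k)$ be given by Lemma 3.

Let $\mathcal F$ be the foliation of $Z$ with leaves $\{y\}\times(\theta+P_y)$. Its tangent bundle is a pullback of $\xi$, so it has a formal smoothing that is standard near $Y_0\times T^d$. Apply Lemma 2, and shrink $Y$ around $Y_1$. We obtain a sliced smoothing $Z'$ of $Z$, standard near $Y_0\times T^d$.

There is a smooth map $q:Z'\to Z$ of the form
$$q(y,\theta)=(y,\theta+w(y,\theta)),\qquad w(y,\theta)\in P_y,\quad |w|<\delta/20,$$
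which is the identity over a neighbourhood $O$ of $Y_0$ on which $Z'=Z$. To construct it, take foliation charts that are affine on the leaves. Keep the transverse coordinates, which are smooth on $Z'$, and approximate the leaf coordinates by smooth functions on $Z'$. Then average these local maps affinely with a partition of unity on $Z'$, using only the identity near $Y_0\times T^d$.

Fix a smooth function $\chi:Y\to[0,1]$ that vanishes near $Y_0$, with $\operatorname{supp}(1-\chi)\subset O$. Fix a metric on $Z'$, and let $H\subset TZ'$ be the orthogonal complement of the leaves.

Since $q$ preserves the transverse coordinates,
$$dq(H_z)\oplus P_y=\mathbb R^k\quad\text{for }z=(y,\theta).\tag{1}$$
All of these objects remain fixed from now on.

### Step 2. The oscillating map

The parameters are a positive integer $\lambda$, a polynomial map $Q:\mathbb R^d\to\mathbb R^d$, a number $R$, and a small $\varepsilon>0$. We require each coordinate of $Q\circ\Phi$ to have $C^1$ norm at most $1$. Put
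$$m=R/\varepsilon,\qquad \Psi=\Phi+Q\circ\Phi+\lambda t\mathbf 1 .$$

Choose a smooth nondecreasing function $\rho_\varepsilon:\mathbb R\to\mathbb R$ that commutes with integer translations, equals $\frac12$ on $[\varepsilon,1-\varepsilon]$, and satisfies $|\rho_\varepsilon^{(i)}|\le C\varepsilon^{-i}$ for $i=1,2$. We apply it to vectors coordinatewise.

Choose smooth maps $A_\varepsilon:U\to\mathrm{Gr}$ converging uniformly on $X$ to $\xi$. Choose smooth fields of projections $\Pi_\varepsilon$ on $TM$ converging uniformly to $\pi^s$. Let both converge so slowly that the $C^2$ norms of $A_\varepsilon\circ\Phi$ and $\Pi_\varepsilon$ are $O(\varepsilon^{-1/2})$. Put $E=\ker\Pi_\varepsilon$, and define
$$b=\big(\rho_\varepsilon(\Psi)-\lambda t\mathbf 1,\ \lambda t,\ A_\varepsilon\circ\Phi\big),\qquad j=(b,\ m\Phi\bmod\mathbb Z^d):W\to Z .$$
The first component of $b$ is within $2\sqrt d$ of $\Phi$, so $b(W)\subset Y_1$ for small $\varepsilon$. Moreover
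$$j(x,1)=j(fx,0).\tag{2}$$

Let $B_\varepsilon\subset W$ be the closed set where at least two coordinates of $\Psi$ are within $\varepsilon$ of $\mathbb Z$. Off $B_\varepsilon$ we have $\rho_\varepsilon(\Psi)\in\Delta$, so $b\in Y_0$ there.

**Transversality estimate.** There are constants $C_1$ and $r_0\in(0,\frac12)$, depending only on Step 1, with the following property. Suppose $R\ge C_1\lambda$ and $\varepsilon$ is small. Then $|dj|\le C_1m$. Moreover, if the $Y$-coordinate of $z\in Z'$ is within $r_0$ of $b(x,t)$, then
$$L:E_x\oplus H_z\to\mathbb R^k,\qquad L(v,h)=dq(h)-dj(v),$$
is an isomorphism, and
$$m|v|+|h|\le C_1|L(v,h)|.\tag{3}$$

To see this, note that by compactness (1) holds uniformly over a compact neighbourhood $Y_2$ of $Y_1$. It remains uniformly true if $P_y$ is replaced by any $u$-plane in $\mathbb R^k$ within some fixed angle $\kappa$ of it. Choose $r_0$ so that the closed $r_0$-ball about each point of $Y_1$ lies in $Y_2$, and $P_y$ varies by less than $\kappa/2$ on it.

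Now $dj/m=(db/m,d\Phi)$, with $|db|/m\le C\lambda/R$. Both $d\Phi(E)$ and $P_b$ tend to $\xi$ as $\varepsilon\to0$. So for large $R/\lambda$ and small $\varepsilon$, the map $dj/m$ is uniformly injective on $E$, with image within $\kappa/2$ of $P_b$. This proves the estimate.

We now fix an integer $\lambda$ and the number $R$ by
$$\lambda\ge2(1+C_1^2)(1+\sup|d\Phi|),\qquad R=C_1\lambda .\tag{4}$$

### Step 3. The choice of $Q$

Let $K=\bigcap_\varepsilon B_\varepsilon$, the set where at least two coordinates of $\Psi$ are integers. It descends to a subset of $X$.

**Claim.** *For almost every $Q$ of degree at most $n$, each forward orbit of the suspension semiflow on $X$ meets $K$ at most $n$ times.*

Let $\mathcal Q$ be the vector space of these $Q$. Suppose $n+1$ distinct points $\Phi(f^{l_i}x,t_i)$, $0\le i\le n$, lie in $K$. Fix the $l_i$, the two coordinates involved at each point, and their integer values. There are countably many such choices.

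Each choice imposes $2n+2$ equations on $(Q,x,t_0,\dots,t_n)$. They are affine in $Q$ and independent, because polynomials of degree $n$ interpolate at $n+1$ distinct points. There are only $2n+1$ variables besides $Q$. The solution set therefore has dimension less than $\dim\mathcal Q$, and projects to a null set in $\mathcal Q$.

There are countably many periodic orbits. Meeting a given one imposes two equations with one variable besides $Q$, so for almost every $Q$ the set $K$ misses them all. Visits to $K$ at distinct times then occur at distinct points. This proves the claim.

Fix such a $Q$, small enough for Step 2. Only $\varepsilon$ still varies. From now on, constants are independent of $\varepsilon$, and $o(1)$ refers to $\varepsilon\to0$.

### Step 4. The manifold $M'$ and the map $f'$

Define
$$W'=\{(x,t,z)\in W\times Z':\ j(x,t)=q(z)\},\qquad p(x,t,z)=x .$$
This set is compact, because $q$ preserves the $Y$-coordinate. By (3) it is a smooth manifold, and $t:W'\to[0,1]$ is a submersion. Call the fibres $W'_t$, and put $M'=W'_0$.

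For a tangent vector $(v,\zeta)$ of $W\times Z'$, put
$$\|(v,\zeta)\|^2=|v|^2+m^{-2}|\zeta|^2 .$$
Over $b^{-1}(O)$, the manifold $W'$ is simply the graph of $j$. In particular it is nonempty, and
$$|dp\,v|\le\|v\|\le C|dp\,v|\quad\text{for }v\in TW'_t\text{ lying over }W\setminus B_\varepsilon.\tag{5}$$

Over $b^{-1}(O)$, let $V_0=(\partial_t,dj\,\partial_t)$. On all of $W'$, let $V_1=(\partial_t+v,h)$, where $L(v,h)=dj(\partial_t)$. Both vector fields are tangent to $W'$. Put
$$V=(1-\chi)V_0+\chi V_1 .$$
Since $dt(V)=1$, its flow gives diffeomorphisms $\varphi_t:M'\to W'_t$.

By (2), the formula $\hat f(x,1,z)=(fx,0,z)$ defines a map $\hat f:W'_1\to M'$. It is the pullback of the covering $f$ along $p$. So it is a smooth covering, and a diffeomorphism if $f$ is one. Its derivative and inverse derivative are uniformly bounded. Define
$$f'=\hat f\circ\varphi_1 .$$
The flow gives a homotopy $pf'\simeq fp$.

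### Step 5. Estimates for one iterate

We have $dp(V)\in E$ and $|dp(V)|\le C_1^2$, and $dp(V)=0$ off $B_\varepsilon$. By (4), each coordinate of $\Psi$ therefore increases along a flow line at a rate between $\lambda/2$ and $2\lambda$.

On a given flow line, let $J\subset[0,1]$ be the set of times at which some coordinate of $\Psi$ is within $\varepsilon$ of $\mathbb Z$. Then $J$ is a union of boundedly many intervals, of total length $O(\varepsilon)$. It contains all times spent over $B_\varepsilon$. Consequently
$$\operatorname{dist}(pf',fp)=O(\varepsilon).\tag{6}$$

Next we show that $\|\nabla V\|=O(1/\varepsilon)$. Multiply the metric $\|\cdot\|^2$ by $m^2$, so that $Z'$ has its fixed metric and lengths in $W$ are multiplied by $m$. In this metric $j$ has bounded first and second derivatives, and $E$ has bounded first derivative. The objects $q,H,\chi$ are fixed and are used only on a fixed compact set. By (3), $L^{-1}$ is bounded.

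The formulas for $V_0$ and $V_1$ now show that $V/m$ has bounded covariant derivative along $W'$ in $W\times Z'$. The intrinsic covariant derivative is its tangential part, so it is bounded too. The operator norm of $\nabla V$ is unchanged by constant rescaling of the metric, and the assertion follows.

By Gronwall's inequality, the flow distorts vectors by a bounded factor during $J$. On each of the boundedly many complementary intervals, $V=V_0$ near the flow line. There $dp(D\varphi_tv)$ is constant, and (5) applies. Hence
$$C^{-1}\|v\|\le\|D\varphi_tv\|\le C\|v\|\qquad(v\in TM',\ 0\le t\le1).\tag{7}$$
The same bounds, with a larger constant, hold for $Df'$.

On tangent vectors to the fibres $W'_t$, put $S=\pi^s\circ dp$. We claim that
$$\big|\,|S\,D\varphi_tv|-|Sv|\,\big|=o(1)\|v\|.\tag{8}$$
Take a curve $z(a)$ in $M'$ with $z'(0)=v$, and put $\gamma(t,a)=p\,\varphi_t(z(a))$. Write $\Pi=\Pi_\varepsilon$. Since $\Pi\,\partial_t\gamma=0$ identically,
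$$\nabla_t(\Pi\,\partial_a\gamma)=(\nabla_{\partial_t\gamma}\Pi)\,\partial_a\gamma-(\nabla_{\partial_a\gamma}\Pi)\,\partial_t\gamma .$$
At $a=0$ the right side vanishes off $J$. On $J$ it is $O(\varepsilon^{-1/2})\|v\|$ by (7). Integrating, and using $\Pi\to\pi^s$, gives (8).

Since $S\circ D\hat f=Df\circ S$, it follows that
$$|S\,Df'v|\le\mu^{-1}|Sv|+o(1)\|v\|.\tag{9}$$

### Step 6. Hyperbolicity

Call $z\in M'$ *bad* if the segment $\{pz\}\times[0,1]$ meets $B_\varepsilon$, and *good* otherwise. Near a good point $z$ we have $pf'=fp$ exactly, and (5) holds at both $z$ and $f'z$.

Fix $T$. For small $\varepsilon$, at most $2n$ of any $T$ consecutive points of an $f'$-orbit are bad. Otherwise let $\varepsilon\to0$ and use (6). In the limit we get $x\in M$ and $2n+1$ indices $l$ with $(f^lx,t_l)\in K$ for some $t_l\in[0,1]$. The times $l+t_l$ take at least $n+1$ distinct values, contradicting Step 3.

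Let $v\in TM'$ and $v_l=D(f'^l)v$ for $0\le l\le T$. By (7) and (9),
$$|Sv_l|\le\mu^{-l}|Sv|+o(1)\|v\|.\tag{10}$$

Suppose now that $Sv=0$. At a bad step, $\|v_{l+1}\|\ge c\|v_l\|$. Along a run of $i$ good steps we have $dp\,v_{l+i}=Df^i(dp\,v_l)$, so (5) and (10) give
$$\|v_{l+i}\|\ge c\mu^i\|v_l\|-o(1)\|v\| .$$
Here $c\in(0,1)$ depends on neither $T$ nor $\varepsilon$. There are at most $2n$ bad steps and at most $2n+1$ runs of good steps. Therefore
$$\|v_T\|\ge\big(c^{4n+1}\mu^{T-2n}-o(1)\big)\|v\|\quad\text{if }Sv=0.\tag{11}$$

Choose $T$ so that $c^{4n+1}\mu^{T-2n}\ge5$; then also $\mu^{-T}\le\frac15$. If $f$ is expanding, then $S=0$, and (11) shows that $f'$ is expanding for small $\varepsilon$.

Suppose $f$ is Anosov. Given $v^s\in E^s$, solve $L(v,h)=dj(v^s)$. The vector $(v^s+v,h)$ is tangent to $M'$, has norm at most $C|v^s|$, and is sent by $S$ to $v^s+o(1)|v^s|$. So $S$ is onto and has a uniformly bounded right inverse.

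Split $TM'=\ker S\oplus(\ker S)^\perp$. Use the norm $\|\cdot\|$ on the first summand and the uniformly equivalent norm $|S\cdot|$ on the second. For small $\varepsilon$, (7), (10) and (11) show that the blocks $a_{ij}$ of $D(f'^T)$ satisfy
$$|a_{11}v|\ge4|v|,\qquad|a_{22}|\le\tfrac14,\qquad|a_{12}|\le C(T),\qquad|a_{21}|=o(1).$$
Multiply the norm on the second summand by $4C(T)$. For small $\varepsilon$, both off-diagonal blocks then have norm at most $\frac14$.

Write $v=(v',v'')$ in this splitting, and use the maximum of the two norms. The map $D(f'^T)$ sends the cone $|v''|\le|v'|$ strictly into itself and expands its vectors. Its inverse does the same to the cone $|v'|\le|v''|$. By the cone criterion [KH, §6.4], $f'^T$ is Anosov, and hence so is $f'$.

The bundle $E^s(f')$ has rank $s$ and lies in the second cone. On it, $\|v\|\le C'|Sv|$ with $C'$ independent of $\varepsilon$. By (8), for small $\varepsilon$ every $S\circ D\varphi_t$ is therefore a bundle map $E^s(f')\to E^s(f)$. The maps $Df\circ S\circ D\varphi_t$ form the required homotopy from $Df\circ S$ to $S\circ Df'$.

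### Step 7. The smooth structure of $M'$

Write $v\in\mathbb R^k$ as $(v_1,v_2)$ according to $Z=Y\times T^d$. Put $\ell(v)=(r_0v_1/3,\ v_2/10)$, viewed in the product of lines and circles containing $Z$. The map $\ell$ is injective on $D_3$.

Pull back the smooth structure of $M\times Z'$ by the open embedding
$$\eta:M\times\operatorname{int}D_3\to M\times Z,\qquad\eta(x,v)=(x,\ j(x,0)+\ell(v)).$$
Call the result $\Sigma$. Since $\eta$ is smooth for the standard structures, the class of $\Sigma$ is the pullback of the class of $Z'$ under $j(\cdot,0)$. The $U$-coordinate of $j(\cdot,0)$ is homotopic in $U$ to $\Phi(\cdot,0)$ along straight lines. By Lemma 2 and Step 1, the class of $\Sigma$ is therefore $\mathrm{st}\,\sigma$.

Consider the smooth map $\Theta(x,z)=q(z)-j(x,0)$ on $M\times Z'$. Its zero set is $M'$. Over $\ell(D_3)$ it is proper, and its derivative on $E\oplus H$ is the isomorphism $L$.

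Lift the radial paths of $\ell(D_2)$ tangentially to $E\oplus H$. This gives a smooth embedding
$$e:M'\times D_2\to M\times Z',\qquad\Theta(e(z_0,v))=\ell(v).$$
Write $e(z_0,v)=(x,z)$. By (3), $\operatorname{dist}(x,pz_0)=O(1/m)$. Since $z=q(z)-(0,w(z))$, we have
$$\eta^{-1}e(z_0,v)=\big(x,\ v-(0,10w(z))\big).$$
For small $\varepsilon$ this is within $\delta$ of $(pz_0,v)$. By Lemma 3, $p:M'\to M$ is homotopic to a homeomorphism $g$ with $[g]=\mathrm{st}\,\sigma$. This proves Proposition 4. ∎

## 6. Proof of Theorem A

*Necessity.* By (R1) and (R2), we may assume that $g$ is a conjugacy. In the Anosov case, apply Proposition 1. In the expanding case, $f$ is a local diffeomorphism for both smooth structures, so $f^*[g]=[g]$.

*Sufficiency.* By (S2), it is enough to construct the required map on some smooth structure of class $[g]$. After a $C^1$-small perturbation, we may assume that $f$ is smooth.

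Suppose $f$ is expanding. By (S1) and obstruction theory, $\mathrm{st}:\mathcal S(TM)\to[M,F]$ is bijective. It commutes with $f^*$, so $[g]=\mathrm{st}\,\sigma$ with $\sigma$ invariant. Apply Proposition 4.

Suppose $f$ is Anosov. If a bundle has rank at most three, its class contributes zero by (S1), and we skip the corresponding step below.

Apply Proposition 4 to $\sigma^u$. This gives $f'$, $S$ and $g_1:M'\to M$ with $[g_1]=\mathrm{st}\,\sigma^u$. The class $S^*\sigma^s\in\mathcal S(E^s(f'))$ is $f'$-invariant, because $S\circ Df'\simeq Df\circ S$. Its stabilisation is $g_1^*\,\mathrm{st}\,\sigma^s$.

Apply Proposition 4 again, to $f'^{-1}$ and this class, and invert the resulting diffeomorphism. We obtain an Anosov diffeomorphism $f''$ of a manifold $M''$ and a homeomorphism $g_2:M''\to M'$ with $g_1g_2f''\simeq fg_1g_2$. By (S2),
$$[g_1g_2]=\mathrm{st}\,\sigma^u+\mathrm{st}\,\sigma^s=[g].\qquad∎$$

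## 7. Applications

### Proof of Theorem B

In dimensions at most three, homeomorphic smooth manifolds are diffeomorphic. So let $n\ge5$. By [Sh, G], our manifold is homeomorphic to an infranilmanifold $M=\Gamma\backslash G$ that has an expanding map.

By [DD], we may write $\Gamma\subset G_{\mathbb Q}\rtimes\Xi$, where $G_{\mathbb Q}$ is the rational Mal'cev completion of $\Gamma\cap G$, and $\Xi$ is a finite group preserving a positive grading of the rational Lie algebra. Let $\delta_a$ be the automorphism that multiplies the degree $i$ part by $a^i$.

For $\gamma=(x,\phi)\in\Gamma$ we have
$$\delta_a\gamma\delta_a^{-1}=(\delta_a(x)x^{-1})\,\gamma .$$
The Mal'cev coordinates of $\delta_a(x)x^{-1}$ with respect to $\Gamma\cap G$ are rational polynomials in $a$ that vanish at $a=1$. Apply this to finitely many generators of $\Gamma$. We get an integer $a_0$ such that $\delta_a\Gamma\delta_a^{-1}\subset\Gamma$ whenever $a\equiv1\pmod{a_0}$.

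Choose such an $a>1$ that is prime to $|\pi_iF|$ for all $i\le n$. Then $\delta_a$ induces an expanding map $f$ of $M$ whose degree is a power of $a$. By transfer, $f^*$ is injective on the finite groups $H^*(M;\pi_iF)$ for $i\le n$, and hence bijective.

By the Atiyah–Hirzebruch spectral sequence for the $n$-th Postnikov truncation of $F$, the map $f^*$ is bijective on the finite group $[M,F]$. Some iterate of $f$ therefore fixes every class, and Theorem A applies to that iterate. ∎

### Proof of Theorem C

For $r\ge2$, the Pisot polynomial $x^r-x^{r-1}-\dots-x-1$ has one root outside the unit circle and all other roots strictly inside. Let $L_r\in GL_r(\mathbb Z)$ be its companion matrix.

The automorphism $L_n^{-1}$ of $T^n$ has $s=1$ and $u=n-1\ge5$. By (S1), the map $F_{n-1}\to F$ is $(n+1)$-connected. So $\mathrm{st}:\mathcal S(E^u)\to[T^n,F]$ is a bijection of finite sets. Some power of $L_n^{-1}$ fixes every element of $\mathcal S(E^u)$. Theorem A applies to that power, with $\sigma^s$ standard. ∎

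### Connected sums with exotic spheres

For $n-k\ge5$, the Gromoll group $\Gamma^n_k\subset\Theta_n$ is the image of $\pi_nF_{n-k}$; see [CS, §2.1]. The class of $M\#\Sigma$ is the pullback of $\Sigma\in\pi_nF$ under the collapse map $M\to S^n$.

Proposition 4 gives the following strengthening of [FG1] when $u\ge5$. *If $M$ has an Anosov diffeomorphism $f$ with $u\ge5$, and $\Sigma\in\Gamma^n_s$, then $M\#\Sigma$ has one with the same ranks.* Indeed, a lift of $\Sigma$ to $\pi_nF_u$ defines a class in $\mathcal S(E^u)$ supported in a disc. Up to isotopy there are only finitely many parametrised discs with a trivialisation of $E^u$. So a power of $f$ fixes this class.

There is also a restriction in the opposite direction.

**Proposition 5.** *Let $M$ be an $n$-dimensional nilmanifold. If $M\#\Sigma$ has an Anosov diffeomorphism with $s,u\ge8$, then $\Sigma\in\Gamma^n_3$.*

*Proof.* The stable and unstable bundles of an affine map of a nilmanifold are trivial. By (R1), (R2) and Proposition 1, the class of $M\#\Sigma$ factors through the Whitney sum map $F_s\times F_u\to F$. Put $l=n-3$. We show that the class also factors through $F_l$.

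By (S1), $F_{a-1}\to F_a$ is $(a+1)$-connected for $a\ge6$. So there are CW complexes $X_5\subset X_6\subset\cdots$ with compatible weak equivalences $X_a\to F_a$, such that every cell of $X_a\setminus X_{a-1}$ has dimension at least $a+2$.

Take a cell of $X_s\times X_u$ of dimension at most $n$. Let $a,b\ge5$ be minimal such that it lies in $X_a\times X_b$.

* If $a,b\ge6$, then $a+b+4\le n$.
* If $a=5$ or $b=5$, then $a+b\le5+\max(s,u)\le n-3$.

So the $n$-skeleton lies in $\Omega=\bigcup_{a+b\le l}X_a\times X_b$. By cellular approximation, our class factors through $\Omega$.

For $0\le t\le\pi/2$, define an isometric embedding $\iota_t:\mathbb R^l\to\mathbb R^{2l}$ by
$$\iota_t(e_i)=\cos t\;e_{l+1-i}+\sin t\;e_{l+i}.$$
If $a+b\le l$, then $\mathbb R^a\perp\iota_t\mathbb R^b$. Let $\mathrm{Top}(a)\times\mathrm{Top}(b)$ act on these two subspaces, and trivially on their orthogonal complement.

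The induced maps $F_a\times F_b\to F_{2l}$ are compatible as $a$ and $b$ vary. They give a homotopy of maps $\Omega\to F_{2l}$, from a map into $F_l$ at $t=0$ to the Whitney sum at $t=\pi/2$. Thus the class factors through $F_l$.

The pair $(F,F_l)$ is $(n-1)$-connected. The obstruction to such a factorisation therefore lies in $H^n(M;\pi_n(F,F_l))\cong\pi_n(F,F_l)$. The collapse map has degree one, so this obstruction is the image of $\Sigma$. It vanishes, and hence $\Sigma$ comes from $\pi_nF_{n-3}$. ∎

### Proof of Theorem D

For $r\ge3$, let $M_r$ be the nilmanifold whose fundamental group is the free $2$-step nilpotent group on $r$ generators. Its Lie algebra is $\mathbb R^r\oplus\Lambda^2\mathbb R^r$, and its dimension is $r(r+1)/2$.

Both $L_r$ and $\Lambda^2L_r$ are hyperbolic, so $M_r$ has an Anosov automorphism. So does $M_r\times T^l$ for $l\ge2$.

*Every hyperbolic automorphism of $M_r\times T^l$, $l\ge0$, has $s,u\ge r$.* To see this, let $\lambda_i$, $i\in\mathbb Z/r$, be its eigenvalues on the Lie algebra modulo the centre. Their product is $\pm1$. Its eigenvalues on the commutator subalgebra are the products $\lambda_i\lambda_j$ over unordered pairs $i\ne j$.

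For $c\in\mathbb Z/r$, collect the $\lambda_i$ with $2i=c$ and the $\lambda_i\lambda_j$ with $i+j=c$. These $r$ collections are disjoint, and each has product $\pm1$. Each therefore contains an eigenvalue inside the unit circle and one outside. This proves the assertion.

*The case $n=6$.* Take $M=M_3$. By (S1), $[M,F]=H^3(M;\mathbb Z/2)$. This group is nonzero, because the Heisenberg $3$-manifold is a retract of $M$. Choose $g:N\to M$ with $[g]\ne0$.

An Anosov diffeomorphism of $N$ would have $s=u=3$, by (R2) and the assertion above. Since $F_3$ is contractible, Theorem A would give $[g]=0$. So $N$ has no Anosov diffeomorphism.

*The case $n\ge39$, $n\equiv3\pmod4$.* Take $M=M_8\times T^{n-36}$. Let $\Sigma$ be the Milnor sphere, which bounds a parallelisable manifold of signature $8$. By a theorem of Weiss [W1, W2], $\Sigma\notin\Gamma^n_3$.

An Anosov diffeomorphism of $M\#\Sigma$ would have $s,u\ge8$, contradicting Proposition 5. ∎

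### The exotic $5$-tori

These have expanding maps by Theorem B. If a smooth manifold homeomorphic to $T^5$ has an Anosov diffeomorphism with $\{s,u\}=\{2,3\}$, then Theorem A and (S1) give $[g]=0$. The manifold is then the standard torus.
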